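# The Minimax Regret of Bandit Linear Optimization on Every Decision Set

Claude

*Autonomous unpublished manuscript*

## Abstract

Bandit linear optimization models an agent that repeatedly picks a strategy, for instance in an extensive-form game, and observes only the resulting loss. The optimal regret is known up to logarithms in the worst case over decision sets, and for a few structured families. In this paper we determine it for every compact decision set $\mathcal X\subset\mathbb R^d$ with bounded affine losses. Against adaptive environments, the minimax expected regret to a fixed comparator, divided by $\sqrt T$, converges to a constant $\kappa(\mathcal X)\in(0,\infty]$ given by a convex variational problem. The constant is exact for noisy feedback, and correct within a factor $\pi$ for noiseless feedback. It is attained by following the regularized leader with least-squares loss estimates. We also show that guarantees against a fixed comparator cannot always be upgraded to high probability. There is a finite set on which the expected regret to every fixed comparator is $O(\sqrt{dT\log d})$, while every algorithm has expected regret $\Omega(d^{5/8}\sqrt T)$ to the best comparator in hindsight.

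## 1 Introduction

In tree-form sequential decision making (TFSDM), strategies form a polytope and losses are linear in the strategy. Farina, Schmucker, and Sandholm (2021) gave a linear-time algorithm with $O(\sqrt T)$ regret for this problem under bandit feedback. Like the earlier algorithm of Abernethy, Hazan, and Rakhlin (2008), it has three parts: a regularizer, an unbiased sampling scheme, and a loss estimate obtained by inverting the second moments of that scheme. It controls $\max_z\mathbb E[R^T(z)]$, where $R^T(z)$ is the regret to comparator $z$. Its authors point out that it does not control $\mathbb E[\max_zR^T(z)]$.

Two general questions lie behind this work. How small can the regret be on a given decision set, and does the three-part construction reach that value? And can a guarantee against each fixed comparator always be turned into an equally good guarantee against the best comparator in hindsight?

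We answer both. Let $\mathcal C(x)$ be the set of covariances of distributions on $\mathcal X$ with mean $x$. Up to a limit at the boundary, made precise in Section 3, define

$$\kappa(\mathcal X)=\inf\Big\{\sup u:\ u\text{ concave},\ \ \inf_{C\in\mathcal C(x)}\operatorname{tr}\big((-\nabla^2u(x))^{-1}C^{-1}\big)\le u(x)\ \text{ for all }x\Big\}.$$

Our main result (Theorem 3) says that the minimax value of $\max_z\mathbb E[R^T(z)]/\sqrt T$ converges to $\kappa(\mathcal X)$, and that the three-part construction attains it. The upper and lower bounds are both non-asymptotic. For example, the minimax regret on the hypercube is $(1\pm\varepsilon)d\sqrt T$ once $T\ge\operatorname{poly}(d/\varepsilon)$. On the Euclidean ball it is $\Theta(d\sqrt{T\log T})$. So the factor $\sqrt{\log T}$, which Farina et al. removed for trees, cannot be removed in general.

The answer to the second question is negative, by a polynomial factor (Theorem 4).

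### 1.1 Overview of the Approach

The key fact is that $\operatorname{tr}(H^{-1}C^{-1})$ is *jointly* convex in the Hessian $H$ and the covariance $C$. Choosing a regularizer and a sampling scheme together is therefore a convex problem, and its solutions can be smoothed by averaging. We use this in both directions.

For the upper bound, we smooth a feasible $u$ in the local norm of a barrier and use $-\sqrt{T+1-t}\,u$ as the main part of the regularizer. The decrease in this coefficient pays for the variance of the loss estimate.

For the lower bound, the environment draws the comparator as the endpoint of a martingale and spends one block of rounds on each increment. Within a block, it rewards only the part of the increment that the agent has not yet learned. The agent gains nothing from these rewards, while the van Trees inequality shows that the comparator does. After smoothing, the value of the best martingale is a feasible $u$.

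For the separation, we build a polytope whose blocks of coordinates become hard to explore one at a time. A hidden key makes each block harder still. A comparator fixed in advance gives away its key after a few blocks, but a comparator chosen in hindsight need not.

### 1.2 Relationships to Related Research

For general sets, Dani, Hayes, and Kakade (2008) and Bubeck, Cesa-Bianchi, and Kakade (2012) developed the bounds $O(d\sqrt{T\log T})$ and $O(\sqrt{dT\log|\mathcal X|})$. These can be polynomially loose on a given set. Recent work treats paths and game trees (Maiti et al. 2025) and $m$-sets (Bacchiocchi, Cesari, and Colomboni 2026). The information ratio (Russo and Van Roy 2016; Lattimore and György 2021) gives upper bounds. The decision-estimation coefficient (Foster et al. 2022) gives upper and lower bounds, with a gap involving $\log|\mathcal X|$, which is typically polynomial in $d$. Maiti, Xu, and Jamieson (2026) characterize non-adaptive best-arm identification by a Gaussian width. A $\sqrt{\log T}$ lower bound was known for decision sets that change over time (Li, Wang, and Zhou 2019). We know of no earlier characterization of bandit regret for arbitrary sets, even up to logarithms.

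With full information, Srebro, Sridharan, and Tewari (2011) showed that mirror descent is always nearly optimal. Theorem 3 is a bandit counterpart of that result. Soleymani et al. (2026) give matching full-information bounds for extensive-form games.

High-probability bounds were developed by Bartlett et al. (2008), Abernethy and Rakhlin (2009), Lee et al. (2020), and Zimmert and Lattimore (2022). They match the known fixed-comparator bounds up to logarithms for general sets, for paths (Maiti et al. 2025), and for the ball with homogeneous losses (Mayo 2026). Theorem 4 shows that this pattern does not hold set by set.

Several of our tools come from elsewhere. Martingale control problems describe $\sqrt T$ terms in repeated games with incomplete information (Mertens and Zamir 1977; De Meyer 1996; Gensbittel 2013). Differential equations have been applied to finite-armed bandits (Bayraktar, Ekren, and Zhang 2022; Kobzar and Kohn 2022). Signalling the receiver's current estimation error goes back to Schalkwijk and Kailath (1966) and Kyle (1985). Smoothing convex Bellman inequalities follows Krylov (2000), and the joint convexity above is classical (Ando 1979). The upper bound in Theorem 4 builds on Russo and Van Roy (2016) and the minimax argument of Bubeck et al. (2015).

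## 2 Review of Bandit Regret Minimization

Let $\mathcal X\subset\mathbb R^d$ be compact and let $K=\operatorname{co}\mathcal X$. After passing to the affine hull, we assume that $K$ has nonempty interior.

At time $t$ the environment picks an affine function $\ell^t$ with $|\ell^t|\le1$ on $\mathcal X$. It may randomize and may use everything that happened before time $t$. The agent draws $y^t\in\mathcal X$ from a distribution determined by its past actions and feedback, and observes a number $r^t$.

* With **exact feedback**, $r^t=\ell^t(y^t)$.
* With **noisy feedback**, the environment draws $r^t\in[-1,1]$ with conditional mean $\ell^t(y^t)$. An example is the realized payoff of one play of a game with chance moves.

Define

$$R^T(z)=\sum_{t=1}^T\big(\ell^t(y^t)-\ell^t(z)\big),\qquad \mathfrak R_T=\inf_{\text{agent}}\ \sup_{\text{environment}}\ \max_{z\in\mathcal X}\ \mathbb E[R^T(z)].$$

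The symbol $\mathfrak R_T$ refers to noisy feedback. We write $\mathfrak R_T^{\rm ex}\le\mathfrak R_T$ for exact feedback.

Affine and linear losses coincide whenever the strategies lie in a hyperplane that misses the origin. This holds for sequence-form strategies, paths and matchings. In particular, exact feedback includes the TFSDM problem of Farina et al., after rescaling $[0,1]$ to $[-1,1]$.

**Conventions.** We choose coordinates in which the largest ellipsoid in $K$ is the unit ball $\mathbb B$. By John's theorem, $K\subseteq d\mathbb B$. We put $K_\gamma=(1-\gamma)K$, so that $K_\gamma+\gamma\mathbb B\subseteq K$. A distribution on $K$ can be randomly rounded to one on $\mathcal X$, which keeps its mean and can only increase its covariance.

We write $\|\cdot\|_F$ and $\|\cdot\|_{\rm tr}$ for the Frobenius and trace norms. The notation $\operatorname{poly}(a)$ stands for $ca^c$, where $c$ is a universal constant that may change between occurrences. Constants in $O(\cdot)$ and $\Omega(\cdot)$ are also universal.

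## 3 Covariances and the Constant $\kappa$

For $x\in\operatorname{int}K$, let $\mathcal C(x)$ be the set of matrices $C\succ0$ with $C\preceq\operatorname{Cov}(p)$ for some distribution $p$ on $\mathcal X$ with mean $x$. For $H\succ0$ and $A\in\mathbb R^{d\times d}$, set

$$\Gamma(x,H)=\inf_{C\in\mathcal C(x)}\operatorname{tr}(H^{-1}C^{-1}),\qquad w(x,A)=\inf_{C\in\mathcal C(x)}\|C^{-1/2}A\|_{\rm tr}.$$

The function $\Gamma$ bounds the expected squared local norm of a loss estimate under the best sampling scheme. The function $w$ will measure what the environment earns by moving the comparator with covariance $AA^\top$.

**Definition 1.** Let $\gamma\in(0,1/2]$. A $C^2$ function $u$ on $\operatorname{int}K_\gamma$ is *$\gamma$-admissible* if, at every $x$,

$$\nabla^2u(x)\prec0\qquad\text{and}\qquad\Gamma(x,-\nabla^2u(x))\le u(x).$$

Let $\kappa_\gamma$ be the infimum of $\sup u$ over such functions. It can only increase as $\gamma$ decreases, and we put $\kappa(\mathcal X)=\lim_{\gamma\downarrow0}\kappa_\gamma$.

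The following properties are proved in Appendix A.

**Lemma 1.**

(a) The set $\{(x,C):C\in\mathcal C(x)\}$ is convex, and $(\gamma/d)I\in\mathcal C(x)$ for $x\in K_\gamma$.

(b) $\Gamma$ is jointly convex. In $H$, it is nonincreasing and homogeneous of degree $-1$.

(c) $w$ is convex in $x$, and continuous and positively homogeneous in $A$. On $K_\gamma$ we have $w(x,A)\le d\gamma^{-1/2}\|A\|_F$. Moreover,

$$\Gamma(x,H)=\max_A\big\{2w(x,A)-\operatorname{tr}(A^\top HA)\big\}.\tag{1}$$

(d) $(8d)^{-1/2}\le\kappa_\gamma<\infty$.

## 4 Construction of the Regret Minimizer

Fix $\gamma=T^{-2/3}$, a $\gamma$-admissible function $u$ with $\Lambda=\sup u<\infty$, and an accuracy $\eta\in(0,1/4]$.

### 4.1 The Regularizer

Let $\psi$ be the entropic barrier of $K_\gamma$, that is, the Fenchel conjugate of $\theta\mapsto\log\int_{K_\gamma}e^{\langle\theta,y\rangle}dy$. Shift it so that its minimum, attained at $x_c$, is zero. It is a self-concordant barrier with parameter $d$ (Bubeck and Eldan 2015; Chewi 2021). Let $\|\cdot\|_x$ be the local norm defined by $\nabla^2\psi(x)$, and let $\|\cdot\|_{*,x}$ be its dual.

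We use three standard facts. The first two hold for every barrier with this parameter (Nesterov and Nemirovskii 1994).

* **(B1)** If $s=\|x'-x\|_x<1$, then $x'\in\operatorname{int}K_\gamma$, and the local norms at $x$ and $x'$ agree within a factor $1/(1-s)$.
* **(B2)** $\psi((1-s)z+sx_c)\le d\log(1/s)$ for $z\in K_\gamma$ and $s\in(0,1]$.
* **(B3)** $\nabla^2\psi(x)^{-1}$ is the covariance of the exponential tilt of the uniform distribution on $K_\gamma$ that has mean $x$. In particular, it belongs to $\mathcal C(x)$.

The Hessian of $u$ may vary arbitrarily fast. The next lemma, proved in Appendix B, removes this difficulty at a cost polynomial in $d$.

**Lemma 2.** There are a $C^3$ function $\tilde u:\operatorname{int}K_\gamma\to[0,\Lambda]$ and matrices $\bar H(x)\succ0$ such that

$$\Gamma(x,\bar H(x))\le\tilde u(x),\qquad-\nabla^2\tilde u(x)+\eta\Lambda\nabla^2\psi(x)\succeq(1-\eta)\bar H(x).$$

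The third derivative of $\tilde u$ at $x$ has norm at most $\Lambda\operatorname{poly}(d/\eta)$ with respect to $\|\cdot\|_x$.

Put $\sigma_t=\sqrt{T+1-t}$ and $\beta=2\eta\Lambda\sigma_0$. The regularizer at time $t$ is $\varphi^t=\beta\psi-\sigma_t\tilde u$. By Lemma 2,

$$\nabla^2\varphi^t\succeq(1-\eta)\sigma_t\bar H+\tfrac\beta2\nabla^2\psi.\tag{2}$$

### 4.2 The Sampling Scheme

Given $x$, take three distributions on $\mathcal X$ with mean $x$:

* $p_1$, whose covariance $C_1$ satisfies $\operatorname{tr}(\bar H(x)^{-1}C_1^{-1})\le(1+\eta)\tilde u(x)$;
* $p_2$, whose covariance dominates $\nabla^2\psi(x)^{-1}$;
* $p_3$, whose covariance dominates $(\gamma/d)I$.

Let $p_x=(1-2\eta)p_1+\eta p_2+\eta p_3$.

### 4.3 The Full Algorithm

At each time $t=1,\dots,T$, the agent does the following.

1. Compute $x^t=\arg\min_x\{\sum_{s<t}\langle\tilde\ell^s,x\rangle+\varphi^t(x)\}$.
2. Play $y^t\sim p_{x^t}$ and observe $r^t$.
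3. Set $\tilde\ell^t=r^tC_t^{-1}(y^t-x^t)$, where $C_t=\operatorname{Cov}(p_{x^t})$.

**Theorem 1.** Let $\varepsilon\in(0,1/2]$ and $T\ge\operatorname{poly}(d/\varepsilon)$. Take $\eta=c_0\varepsilon/(d\log T)$ for a small universal constant $c_0$. With noisy feedback, the algorithm satisfies $\mathbb E[R^T(z)]\le(1+\varepsilon)\Lambda\sqrt T$ for every environment and every $z\in K$.

The proof is in Appendix B.

## 5 Construction of the Environment

In this section $0<\eta\le\gamma\le1/4$. Put $J=1$ for noisy feedback and $J=\pi^2$ for exact feedback.

Let $p=\lceil1/\eta\rceil$, and let $\zeta\in\mathbb R^d$ have independent coordinates with density proportional to $(1-s^2/(2p+3))_+^p$. Each coordinate has mean zero, variance one, and Fisher information

$$\frac{2p^2+p}{2p^2+p-3}\le1+\eta.$$

Thus $\zeta$ is a bounded substitute for a standard Gaussian. The first lemma turns one increment of the comparator into regret.

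**Lemma 3.** Let $x\in K_\gamma$, $\|A\|_F\le1$ and $B\ge\operatorname{poly}(d/\eta)$. For every agent there is an environment, which privately knows $\zeta$, such that

$$\mathbb E\sum_{t=1}^B\big(\ell^t(y^t)-\ell^t(x+A\zeta)\big)\ge(1-4\eta)\,w(x,A)\sqrt{B/J}.$$

The second lemma supplies the increments. Let $\zeta_0,\zeta_1,\dots$ be independent copies of $\zeta$, and put $w(x,0)=0$ on all of $K$.

**Lemma 4.** There are $h\in(0,1)$ with $1/h\le\operatorname{poly}(d/\eta)$ and a $K$-valued martingale $x_{k+1}=x_k+\sqrt hA_k\zeta_k$ with the following properties. The matrix $A_k$ is a function of $x_k$, vanishes when $x_k\notin K_\gamma$, and satisfies $\sqrt h\|A_k\|_F\le1$. Moreover,

$$\mathbb E\sum_{k:\,(1-h)^k\ge\eta^2}h(1-h)^{k/2}w(x_k,A_k)\ge(1-4\eta)(\kappa_{2\gamma}-2\eta d^2).$$

Both lemmas are proved in Appendix C.

**Theorem 2.** Let $\varepsilon\in(0,1/2]$ and $T\ge\operatorname{poly}(d/\varepsilon)$. For every agent there are an environment and a fixed $z\in\mathcal X$ with $\mathbb E[R^T(z)]\ge(1-\varepsilon)\kappa_\varepsilon\sqrt{T/J}$.

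*Proof.* Take $\gamma=\varepsilon/2$ and $\eta=c_0\varepsilon/d^3$. Draw the martingale of Lemma 4 before play begins. For each $k$ in the sum of that lemma, use a block of $B_k=\lfloor hT(1-h)^k\rfloor$ rounds. These lengths sum to at most $T$, and each is at least $h\eta^2T-1$. In block $k$, apply Lemma 3 to $(x_k,\sqrt hA_k,\zeta_k)$, conditionally on the earlier blocks. Use zero losses if $A_k=0$ and in leftover rounds.

Let $z$ be the value of the martingale after the last block. Given $\zeta_0,\dots,\zeta_k$ and the play through block $k$, the mean of $z$ is $x_{k+1}$. Losses are affine, so

$$\mathbb E[R^T(z)]\ge(1-4\eta)\sum_k\sqrt{hB_k/J}\ \mathbb E\,w(x_k,A_k)\ge(1-O(\eta))(\kappa_\varepsilon-2\eta d^2)\sqrt{T/J}.$$

By Lemma 1(d), this is at least the claimed bound when $c_0$ is small. Some realization of the martingale does at least as well as the average, and fixing it fixes $z\in K$. Since the expected regret is affine in $z$, we may then take $z\in\mathcal X$. ∎

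## 6 The Minimax Regret

Theorems 1 and 2 together give the main result.

**Theorem 3.** There is a universal constant $c$ such that, for every compact decision set, every $\varepsilon\in(0,1/2]$ and every $T\ge(d/\varepsilon)^c$,

$$(1-\varepsilon)\,\kappa_\varepsilon\ \le\ \frac{\mathfrak R_T}{\sqrt T}\ \le\ (1+\varepsilon)\,\kappa_{T^{-2/3}}.$$

In particular,

$$\lim_{T\to\infty}\frac{\mathfrak R_T}{\sqrt T}=\kappa(\mathcal X).$$

The same two inequalities hold for $\mathfrak R^{\rm ex}_T$, with the lower bound divided by $\pi$.

Hence $O(\sqrt T)$ regret is possible exactly when $\kappa(\mathcal X)<\infty$. Moreover, if any algorithm guarantees regret $a\sqrt T$ for all large $T$, then the algorithm of Section 4 guarantees $(1+\varepsilon)a\sqrt T$ as soon as $T\ge\operatorname{poly}(d/\varepsilon)$. With exact feedback this holds with an extra factor $\pi$.

The theorem reduces regret bounds to calculus. Our first example is the hypercube, which is the TFSDM problem with one observation point followed by $d$ binary decisions.

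**Corollary 1.** For $\mathcal X=\{\pm1\}^d$ and $T\ge\operatorname{poly}(d/\varepsilon)$, we have $\mathfrak R_T=(1\pm\varepsilon)d\sqrt T$.

*Proof.* Independent sampling has covariance $\operatorname{diag}(1-x_i^2)$. It makes $u=\sum_i\sqrt{1-x_i^2}$ admissible, so $\kappa\le d$.

Conversely, let $u$ be $\gamma$-admissible. Take $0<a<1-\gamma$, and put $b=\sqrt{1-a^2}$, $g_i=\sqrt{a^2-x_i^2}$ and $v=\sum_ig_i$. Since $v$ has infinite inward slope on the boundary of $[-a,a]^d$, the maximum of $v-u$ on that cube is attained in the interior. At that point $-\nabla^2u\preceq-\nabla^2v$. Using $(C^{-1})_{ii}\ge1/C_{ii}\ge1/(1-x_i^2)$, we get there

$$u\ge\Gamma(x,-\nabla^2v)\ge\sum_i\frac{g_i^3}{g_i^2+b^2}\ge v-\frac{db}2.$$

Thus $u(0)\ge d(a-b/2)$, and so $\kappa_\gamma\ge d(1-2\sqrt\gamma)$. Now apply Theorem 3. ∎

**Corollary 2.** For $\mathcal X=\mathbb B$, $d\ge2$ and $T\ge\operatorname{poly}(d)$, both $\mathfrak R_T$ and $\mathfrak R_T^{\rm ex}$ are $\Theta(d\sqrt{T\log T})$. No decision set has a larger order of regret.

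*Proof.* By Lemma 1(b), averaging over rotations preserves admissibility. So we may take $u(x)=f(s)$ with $s=|x|$. Then $H=-\nabla^2u$ has the eigenvalue $-f'(s)/s$ with multiplicity $d-1$, and $\operatorname{tr}C\le1-s^2$ on $\mathcal C(x)$. By Cauchy–Schwarz, $\operatorname{tr}(H^{-1}C^{-1})\operatorname{tr}C\ge(\operatorname{tr}H^{-1/2})^2$. Hence

$$-f(s)f'(s)\ge\frac{(d-1)^2s}{1-s^2}.$$

Integration gives $\kappa_\gamma\ge(d-1)\sqrt{\log(1/(2\gamma))}$. Apply Theorem 3 with $\varepsilon=T^{-1/(2c)}$.

For the upper bound, take any $K$ and let $\psi$ be the entropic barrier of $K$ itself. Since $-x_c/d\in K$, fact (B2) gives $\psi\le L:=d\log((d+1)/\gamma)$ on $K_\gamma$. By (B3), the function $d/a+a(L-\psi)$ is $\gamma$-admissible for every $a>0$. So $\kappa_\gamma\le2\sqrt{dL}$. ∎

In linear terms, Corollary 2 concerns the set $\{1\}\times\mathbb B$. The centered ball with homogeneous losses is an easier problem, with regret $\tilde O(\sqrt{dT})$.

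## 7 Comparators Chosen in Hindsight

Fix $m\ge2$ and an integer $M=\operatorname{poly}(m)$, specified in Appendix D. A vector has $m$ *public blocks* in $\mathbb R^m$ and $m$ *private blocks* in $\mathbb R^{m^2}\otimes\mathbb R^m$. Thus $d=m^2+m^4$.

An action is specified by sign vectors $v_1,\dots,v_m\in\{\pm1\}^m$, a *key* $j\in[m^2]$ and a *level* $L\in[m]$.

* If $L=m$, then public block $k$ is $v_k$ and private block $k$ is $e_j\otimes v_k$, for every $k$.
* If $L<m$, the action also specifies an index $i\in[m]$ and a signed coordinate vector $s$ in the private blocks after $L$. It differs from the case $L=m$ in two ways. Entry $i$ of public block $L$ is zero. The private blocks after $L$ are together equal to $M_\tau s$, where
$$M_\tau=M\big(2m^2(m-L)+\langle\mathbf 1,v_L\rangle^2\big).$$

The *type* $\tau$ of an action is $(j,L,i,s,\langle\mathbf 1,v_L\rangle)$ if $L<m$, and $(j,m)$ otherwise. There are $N\le2m^9$ types. Let $\mathcal X_m$ be the set of all actions.

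**Theorem 4.** The set $\mathcal X_m\subset\mathbb Z^d$ has entries bounded by $\operatorname{poly}(d)$ and satisfies the following.

(a) For every $T$ there is an agent with $\max_z\mathbb E[R^T(z)]=O(\sqrt{dT\log d})$ against every environment, even with noisy feedback.

(b) For $T\ge\operatorname{poly}(d)$ and every agent, there is an environment with exact feedback such that $\mathbb E[\max_zR^T(z)]=\Omega(d^{5/8}\sqrt T)$.

The proof is in Appendix D. Both parts allow adaptive environments, so the gap comes only from exchanging the maximum and the expectation. Since regret is at most $2T$, part (b) also applies to any bound on $\max_zR^T(z)$ that holds with probability $1-1/T$.

To see where the gap comes from, note that the long vectors $M_\tau s$ make later blocks easy to explore while the comparator's $v_k$ is uncertain. The environment must therefore disclose $v_k$ before block $k+1$ becomes hard. If $v_k$ was fixed in advance and rewarded under one key, disclosing it identifies that key. If $v_k$ is chosen afterwards from the agent's estimation errors, it can be independent of everything the agent has seen.

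## 8 Conclusions and Future Research

We determined the minimax fixed-comparator regret on every compact decision set, and showed that a regularizer, an unbiased sampler and a least-squares estimate always attain it. We also showed that regret to the best comparator in hindsight can be polynomially larger.

These results concern regret and not running time. We do not know when a nearly optimal $u$ can be evaluated efficiently. The horizon at which the limit in Theorem 3 is reached depends on how fast $\kappa_\gamma$ converges, and hence on the set. The set $\mathcal X_m$ is not a sequence-form strategy space, so Theorem 4 places no obstacle in the way of high-probability algorithms for trees. It remains to characterize hindsight regret, and regret against oblivious environments, on arbitrary sets, and to close the factor $\pi$ for exact feedback.

# Appendix

## A Properties of $\Gamma$ and $w$

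*Proof of Lemma 1.* **(a)** The covariance of a mixture dominates the mixture of the covariances. For $x\in K_\gamma$, play $x/(1-\gamma)$ with probability $1-\gamma$, and a uniformly random signed coordinate vector otherwise.

**(b)** Perturb $(H,C)$ in a symmetric direction $(H',C')$. Put $Z=H^{-1/2}C^{-1/2}$, $a=H^{-1/2}H'H^{-1/2}$ and $b=C^{-1/2}C'C^{-1/2}$. The second derivative of $\operatorname{tr}(H^{-1}C^{-1})$ is

$$2\big(\|aZ\|_F^2+\langle aZ,Zb\rangle+\|Zb\|_F^2\big)\ge0.$$

Partial minimization over the convex set in (a) preserves convexity. The other two claims are immediate.

**(c)** The variational formula for the trace norm gives

$$2\|C^{-1/2}A\|_{\rm tr}=\inf_{H\succ0}\{\operatorname{tr}(H^{-1}C^{-1})+\operatorname{tr}(A^\top HA)\}.$$

Hence $2w(x,A)=\inf_H\{\Gamma(x,H)+\operatorname{tr}(A^\top HA)\}$. This proves convexity in $x$ and the inequality $\ge$ in (1). For equality, note that $\Gamma(x,\cdot)$ is convex and nonincreasing, so at $H$ it has a subgradient $-Q$ with $Q\succeq0$. For $A=Q^{1/2}$, the last infimum is attained at $H$.

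Homogeneity is clear, and the bound on $w$ follows from (a). Mixing with a fixed $C_0\in\mathcal C(x)$ gives, for every $\delta\in(0,1)$,

$$w(x,A')\le(1-\delta)^{-1/2}w(x,A)+\delta^{-1/2}\|C_0^{-1/2}(A'-A)\|_{\rm tr}.$$

This proves continuity.

**(d)** By (a), a large constant minus $|x|^2$ is admissible. Conversely, every $C\in\mathcal C(x)$ satisfies $C\preceq d^2I$, so $\Gamma(x,H)\ge\operatorname{tr}(H^{-1})/d^2\ge1/\operatorname{tr}H$. If $u$ is admissible with supremum $\Lambda$, it follows that $u+|x|^2/(2d\Lambda)$ is superharmonic inside $\frac12\mathbb B$. As $u\ge0$, this gives $\Lambda\ge u(0)\ge1/(8d\Lambda)$. ∎

## B Analysis of the Regret Minimizer

Let $\xi\in\mathbb R^d$ have density $\chi\propto(1-|\xi|^2)_+^4$. This density is $C^3$, and its derivatives of order at most three have $L^1$ norm at most $\operatorname{poly}(d)$.

### B.1 Proof of Lemma 2

For a parameter $\rho\le1/4$, put $S(x)=\nabla^2\psi(x)^{-1/2}$ and

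$$\tilde u(x)=\mathbb E\,u(x+\rho S(x)\xi),\qquad\bar H(x)=-\mathbb E\,(\nabla^2u)(x+\rho S(x)\xi).$$

These are well defined by (B1). Jensen's inequality and Lemma 1(b) give $\Gamma(x,\bar H(x))\le\tilde u(x)$.

Fix $x$. Since $\xi$ is rotation invariant, the construction commutes with affine changes of coordinates. We may therefore assume that $\nabla^2\psi(x)=I$.

The derivatives of the conjugate of $\psi$ at $\nabla\psi(x)$ are the cumulants of the tilt in (B3), which is log-concave with identity covariance. Those of orders two to five are $O(1)$, by the standard moment bounds for log-concave laws. The map $\nabla\psi$ is the inverse of the gradient of the conjugate. So the derivatives of $\psi$ at $x$ of orders two to five are at most $\operatorname{poly}(d)$. The same then holds for the first three derivatives of $S$, $S^{-1}$ and $\det S^{-1}$ at $x$. The bound $\Lambda\operatorname{poly}(d/\rho)$ on the third derivative of $\tilde u$ follows by differentiating the kernel in

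$$\tilde u(x')=\int u(z)\,\rho^{-d}\det S(x')^{-1}\,\chi\big(S(x')^{-1}(z-x')/\rho\big)\,dz.$$

It remains to bound the Hessian. Since $u$ is concave with values in $[0,\Lambda]$ on the open unit ball around $x$, we have $|\nabla u|\le2\Lambda$ within distance $1/2$ of $x$. Write $H_\xi=-\nabla^2u(x+\rho\xi)$. One integration by parts against $\chi$ gives

$$\mathbb E\|H_\xi\|\le\operatorname{tr}\bar H(x)\le\Lambda\operatorname{poly}(d)/\rho.$$

By the chain rule, there are matrices $G_\xi$ of norm at most $\operatorname{poly}(d)$ such that

$$-\nabla^2\tilde u(x)\succeq\mathbb E\big[(I+\rho G_\xi)^\top H_\xi(I+\rho G_\xi)\big]-\rho\Lambda\operatorname{poly}(d)I.$$

Apply $|a+b|^2\ge(1-\sqrt\rho)|a|^2-|b|^2/\sqrt\rho$ in the norm defined by $H_\xi$. This gives

$$-\nabla^2\tilde u(x)\succeq(1-\sqrt\rho)\bar H(x)-\sqrt\rho\,\Lambda\operatorname{poly}(d)I.$$

Choosing $\rho=\eta^2/\operatorname{poly}(d)$ completes the proof. ∎

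### B.2 Proof of Theorem 1

**The loss estimate.** Let $\mathbb E_t$ condition on the past and on $\ell^t$. Then

$$\mathbb E_t\tilde\ell^t=\nabla\ell^t,\qquad\mathbb E_t[\tilde\ell^t(\tilde\ell^t)^\top]\preceq C_t^{-1}.$$

Because of $p_2$ and $p_3$,

$$\|\tilde\ell^t\|_{*,x^t}^2\le\eta^{-1}(y^t-x^t)^\top C_t^{-1}(y^t-x^t)\le\frac{4d^3}{\eta^2\gamma}.\tag{3}$$

**Stability.** The third derivative of $\varphi^t$ has local norm at most $\beta\operatorname{poly}(d/\eta)$. By (2) and (B1), there is a radius $\varrho=1/\operatorname{poly}(d/\eta)$ such that

$$\nabla^2\varphi^t(x)\succeq(1-\eta)\nabla^2\varphi^t(x^t)\qquad\text{whenever }\|x-x^t\|_{x^t}\le\varrho.$$

By Lemma 1(d), $\beta\ge2\eta\sqrt{T/(8d)}$. Since $\gamma^{-1/2}=T^{1/3}$, inequality (3) gives $\|\tilde\ell^t\|_{*,x^t}\le\beta\varrho/8$ for $T\ge\operatorname{poly}(d/\eta)$. This condition holds under the hypothesis of the theorem.

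Let $D_t$ be the Bregman divergence of $\varphi^t$. The convex function $x\mapsto\langle\tilde\ell^t,x-x^t\rangle+D_t(x\,\|\,x^t)$ vanishes at $x^t$ and is nonnegative on the local sphere of radius $\varrho$. Its minimum is therefore attained within that radius, and is at least $-b_t$, where

$$b_t=\frac{(\tilde\ell^t)^\top\nabla^2\varphi^t(x^t)^{-1}\tilde\ell^t}{2(1-\eta)}.$$

By (2) and the choice of $p_1$, we have $\mathbb E_tb_t\le(1+O(\eta))\,\tilde u(x^t)/(2\sigma_t)$.

**Summation.** Let $\Phi_t=\min_x\{\sum_{s\le t}\langle\tilde\ell^s,x\rangle+\varphi^t(x)\}$. Use the optimality of $x^t$ to expand $\Phi_t$, and bound $\Phi_{t-1}$ by the value of its objective at $x^t$. This gives

$$\Phi_t-\Phi_{t-1}\ge\langle\tilde\ell^t,x^t\rangle+(\sigma_{t-1}-\sigma_t)\tilde u(x^t)-b_t.$$

Now $\sigma_{t-1}-\sigma_t\ge1/(2\sigma_{t-1})$, $\sum_t(1/\sigma_t-1/\sigma_{t-1})\le1$ and $\sum_t1/\sigma_t\le2\sqrt T$. Also $\Phi_0\ge-\Lambda\sigma_0$ and $\varphi^T\le\beta\psi$. Summing and using unbiasedness, every fixed $z'\in\operatorname{int}K_\gamma$ satisfies

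$$\mathbb E[R^T(z')]\le\Lambda\sigma_0+\beta\psi(z')+\Lambda\cdot O(1+\eta\sqrt T).$$

Given $z\in K$, take $z'=(1-1/T)(1-\gamma)z+x_c/T$. Then $\psi(z')\le d\log T$ by (B2), and $R^T(z)\le R^T(z')+2\gamma T+2$. Therefore

$$\mathbb E[R^T(z)]\le\Lambda\sqrt T\big(1+O(\eta d\log T+T^{-1/2})\big)+4T^{1/3}.$$

The choice of $\eta$ and Lemma 1(d) complete the proof. ∎

## C Analysis of the Environment

### C.1 The van Trees Inequality

We use the following form of the inequality (see Gill and Levit 1995). Let $\zeta$ have a compactly supported $C^1$ density with Fisher matrix $\mathcal J_0$. Suppose that $r^s$ is drawn from a one-parameter $C^1$ family with Fisher information at most $J'$. Suppose also that the parameter is $\alpha_s+\langle g_s,\zeta\rangle$, where $\alpha_s$ and $g_s$ are determined by the earlier observations and $y^s$. Then every estimator $\hat\zeta$ based on the rounds before $t$ satisfies

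$$\mathbb E(\zeta-\hat\zeta)(\zeta-\hat\zeta)^\top\succeq\mathcal J^{-1},\qquad\mathcal J=\mathcal J_0+J'\sum_{s<t}\mathbb E\,g_sg_s^\top.\tag{4}$$

Furthermore, $\mathbb E(\zeta_i-\hat\zeta_i)^2\ge1/\mathcal J_{ii}$, even if $\hat\zeta_i$ also uses the other coordinates of $\zeta$.

Indeed, let $S$ be the gradient in $\zeta$ of the joint log-density. It is a sum of orthogonal scores, so $\mathbb ESS^\top\preceq\mathcal J$. Integration by parts gives $\mathbb E(\zeta-\hat\zeta)S^\top=-I$ in the first case and $\mathbb E(\zeta_i-\hat\zeta_i)S_i=-1$ in the second. Both claims follow by Cauchy–Schwarz.

Let $\operatorname{Cos}(a)$ be the distribution with density $a^{-1}\cos^2(\pi s/(2a))$ on $[-a,a]$. Its Fisher information for location is $\pi^2/a^2$.

### C.2 Proof of Lemma 3

Write $w=w(x,A)$ and $n=(1+\eta)B$. We define the environment one round at a time. The rounds before $t$ determine the unconditional law of $y^t$, and hence the deterministic quantities

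$$\mu_t=\mathbb Ey^t-x,\qquad\delta_t=\frac{|\mu_t|}\gamma,\qquad S_t=\mathbb E(y^t-x)(y^t-x)^\top+\frac{\eta\gamma}dI.$$

We read $\mu_t/|\mu_t|$ as zero when $\mu_t=0$. Mix the law of $y^t$, the point $x-\gamma\mu_t/|\mu_t|$, and the distribution from Lemma 1(a), with weights proportional to $1$, $\delta_t$ and $\eta$. The mixture has mean $x$, so $S_t/(1+\delta_t+\eta)\in\mathcal C(x)$.

By the polar decomposition, there is an orthogonal matrix $O_t$ such that, for $N_t=O_tS_t^{-1/2}$, the matrix $N_tA$ is symmetric positive semidefinite. Then

$$\operatorname{tr}(N_tA)=\|S_t^{-1/2}A\|_{\rm tr}\ge(1-\delta_t-\eta)w.\tag{5}$$

Let $e_t$ be $\zeta$ minus its conditional mean given the actions and feedback before round $t$. Define

$$f^t(y)=\langle c_t,y-x\rangle-a_t\langle e_t,N_t(y-x)\rangle,\qquad a_t=\frac{\sqrt{n/J}}{n-t},\qquad c_t=\frac w{\gamma\sqrt{Jn}}\,\frac{\mu_t}{|\mu_t|}.$$

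Since $n-t\ge\eta B$, we have $|f^t|\le\operatorname{poly}(d/\eta)/\sqrt B\le\eta$ on $K$.

With noisy feedback, let $\ell^t=f^t$ and let $r^t$ be a random sign with mean $f^t(y^t)$. With exact feedback, let $\ell^t$ be $f^t$ plus an independent constant drawn from $\operatorname{Cos}(1-\eta)$. In both cases $|\ell^t|\le1$, and the Fisher information of $r^t$ about $f^t(y^t)$ is at most $J/(1-\eta)^2$.

Given the history and $y^t$, the value $f^t(y^t)$ is affine in $\zeta$ with slope $g_t=-a_tN_t(y^t-x)$. The definition of $N_t$ gives $\mathbb Eg_tg_t^\top\preceq a_t^2I$. Comparison with an integral gives $1+J\sum_{s<t}a_s^2\le n/(n-t)$. So (4) yields

$$\mathbb E\,e_te_t^\top\succeq(1-\eta)^2\,\frac{n-t}n\,I.\tag{6}$$

Given the history, $y^t$ is independent of $e_t$, and $e_t$ has mean zero. The expected regret in round $t$ is therefore

$$\langle c_t,\mu_t\rangle+a_t\operatorname{tr}\big(N_tA\,\mathbb Ee_te_t^\top\big)\ \ge\ \frac w{\sqrt{Jn}}\big(\delta_t+(1-\eta)^2(1-\delta_t-\eta)\big)\ \ge\ \frac{(1-\eta)^3w}{\sqrt{Jn}},$$

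by (5) and (6). Summing over the $B$ rounds proves the lemma. ∎

### C.3 Proof of Lemma 4

Put $\bar w=d/\sqrt\gamma$ and $q=2\bar w/\eta+2$. Let $\mathcal A$ be the countable set of rational matrices with $\|A\|_F\le q$. Take $h=1/\operatorname{poly}(d/\eta)$ small enough that $\sqrt h\,q\max(1,|\zeta|)\le\gamma$ always. A further condition of the same form appears below.

**The martingale.** By the contraction principle, there is a bounded Borel function $U\ge0$ on $\mathbb R^d$ that vanishes outside $K_\gamma$ and satisfies

$$U(x)=\sup_{A\in\mathcal A}\Big\{h\,w(x,A)+\sqrt{1-h}\ \mathbb E\,U(x+\sqrt hA\zeta)\Big\},\qquad x\in K_\gamma.\tag{7}$$

Let $\Lambda=\sup U$. By Lemma 1(c), $\Lambda\le2\bar wq$.

Start from a point with $U(x_0)\ge(1-\eta)\Lambda$. While $x_k\in K_\gamma$, let $A_k$ be the first matrix in $\mathcal A$ that attains (7) within $\eta h\Lambda$. Otherwise let $A_k=0$. Steps have length at most $\gamma$, so the martingale stays in $K$. When we unroll (7), the selection errors cost at most $2\eta\Lambda$ and the omitted tail costs at most $\eta\Lambda$. So the sum in the lemma has expectation at least $(1-4\eta)\Lambda$.

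**An admissible function.** It remains to show that $\kappa_{2\gamma}\le\Lambda+2\eta d^2$. Let $\bar U(x)=\mathbb EU(x+\gamma\xi)$, with $\xi$ as in Appendix B. Its derivatives of order at most three are bounded by $\operatorname{poly}(d/\eta)$.

For $x\in K_{2\gamma}$ we have $x+\gamma\xi\in K_\gamma$. Average (7) over these points, using that $w$ is convex in $x$ and continuous in $A$. For every $A$ with $\|A\|_F\le q$, we get

$$\bar U(x)\ge h\,w(x,A)+\sqrt{1-h}\ \mathbb E\,\bar U(x+\sqrt hA\zeta).$$

Let $H=-\nabla^2\bar U(x)$. A second-order Taylor expansion has error $h^{3/2}\operatorname{poly}(d/\eta)$. After dividing by $h/2$ and taking $h$ small enough,

$$2w(x,A)\le\bar U(x)+\operatorname{tr}(A^\top HA)+\eta\qquad\text{for }\|A\|_F\le q.\tag{8}$$

Define $u=\bar U+\eta+\frac\eta2(d^2-|x|^2)$, and put $H'=-\nabla^2u(x)=H+\eta I$. Since $\eta q^2>\Lambda+\eta$, inequality (8) gives

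$$\operatorname{tr}(A^\top H'A)>2w(x,A)\ge0\qquad\text{for }\|A\|_F=q.$$

Hence $H'\succ0$. The left side is quadratic in the scale of $A$ and $w$ is linear, so this inequality also holds for $\|A\|_F\ge q$. Together with (8), it shows that $2w(x,A)-\operatorname{tr}(A^\top H'A)\le u(x)$ for every $A$. By (1), $u$ is $2\gamma$-admissible, and $\sup u\le\Lambda+2\eta d^2$. ∎

## D Analysis of the Separating Set

Put $\delta=(m^4(N+1))^{-2}$, and let $M$ be the least positive integer with $\delta M^2\ge2dm^2$. Every $M_\tau$ is at most $M_*=2Mm^3$. In this appendix $K=\operatorname{co}\mathcal X_m$, in the original coordinates.

### D.1 Exploration from Uncertainty

For $k<m$, call the set of all actions of level greater than $k$ a *$k$-class*. For each type of level $k$, call the set of actions of that type a $k$-class as well. Two actions *conflict at $k$* if they lie in the same $k$-class and have different vectors $v_k$.

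**Lemma 5.** Suppose that $x$ and $x'$ conflict at $k$. If $g$ is supported on the private blocks after $k$ and $\|g\|_1\le M$, then $(x+x')/2+g\in K$.

*Proof.* Fix a key, an index $i$ and the vectors $v_1,\dots,v_k$, and consider the level-$k$ actions with these data. They agree on the first $k$ public and private blocks. On the later blocks, their convex hull is the product of the public cube and the private $\ell_1$ ball of radius $M_\tau\ge2Mm^2(m-k)$.

Suppose first that both levels exceed $k$. Choose $i$ with $v_{k,i}\ne v'_{k,i}$, and set that public entry to zero in both vectors. Their sum is unchanged. The later private blocks of each vector have $\ell_1$ norm at most

$$m^2+M\big(2m^2(m-k-1)+m^2\big)\le2Mm^2(m-k)-M.$$

So each modified vector, plus $g$, lies in one of the hulls above.

Suppose instead that both actions have the same type, of level $k$. Put $a=\langle\mathbf 1,v_k\rangle=\langle\mathbf 1,v_k'\rangle$. Replace $v_k$ and $v_k'$ by their entrywise maximum and minimum. This preserves the sum of the two actions in public and private block $k$. The new coordinate sums are $a\pm b$ with $b\ge2$. The average of the two $\ell_1$ radii therefore grows by $Mb^2$, which leaves room for $g$. ∎

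### D.2 Proof of Theorem 4(a)

**Reduction to a Bayesian problem.** The agent rounds each $r^t$ to a random sign with the same mean, and remembers only its actions and these signs. Let $\mathcal F_t$ be that history before round $t$. Replacing $\ell^t$ by $\mathbb E[\ell^t\mid\mathcal F_t]$ changes neither the law of the history nor $\mathbb E[R^T(z)]$ for any fixed $z$.

The allowed losses form a polytope. So we have a finite zero-sum game in which the environment picks a comparator $X$, together with a vertex of that polytope for each history. By the minimax theorem, it suffices to bound $\mathbb E[R^T(X)]$ against a known mixed strategy of the environment.

Write $\mathbb E_t$ for conditioning on $\mathcal F_t$. Let $\tau$, $L$ and $v_k$ denote the data of $X$. Let $V_k$ list the vectors $v_l\mathbf 1\{L\ge l\}$ for $l\le k$.

**Phases.** Set $t_1=1$ and $t_{m+1}=T+1$. For $k<m$, let $t_{k+1}$ be the first $t\ge t_k$ at which two independent posterior samples of $X$ conflict at $k$ with probability at most $\delta$. If there is no such $t\le T$, set $t_{k+1}=T+1$. Phase $k$ consists of the rounds $t_k\le t<t_{k+1}$.

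When $t_{k+1}\le T$, record the most probable value of $v_k$ in each $k$-class. If the other values in a class have total posterior mass $e$, then the conflict probability is at least $e^2$, so $e\le\sqrt\delta$. Thus the event $\mathcal W$ that some record is wrong for $X$ has probability at most $m(N+1)\sqrt\delta=m^{-3}$. Let $\hat V_{k-1}$ list, for $l<k$, the values recorded for the class of levels greater than $l$.

**The agent.** In phase $k$, draw independent posterior samples $x$ and $x'$. With probability $1/2$, play $x$. Otherwise take $(x+x')/2$. If the samples conflict at $k$, add $M$ times a uniformly random signed coordinate vector of the later private blocks. The result is in $K$ by Lemma 5, and the agent rounds it to an action.

The action has mean $\bar X=\mathbb E_tX$, and its covariance $C$ satisfies

$$C\succeq\tfrac12\operatorname{Cov}_t(X)+m^2\Pi,\tag{9}$$

where $\Pi$ projects onto the private blocks after $k$. Put $\|a\|^2=a^\top Ca$ and $\|a\|_*^2=a^\top C^+a$. All vectors measured by $\|\cdot\|_*$ below lie in the range of $C$.

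**Decomposition of the comparator.** Let $Z=\mathbb E_t[X\mid\tau,V_{k-1}]-\bar X$. The remainder $X-\bar X-Z$ vanishes on the private blocks before $k$. Write it as $P+Y$, where $Y$ is the part in the private blocks after $k$. The type determines $M_\tau s$, so $\mathbb E_t|Y|^2\le m^2$. By (9),

$$\operatorname{Cov}_t(P)\preceq2\operatorname{Cov}_t(X)+2\operatorname{Cov}_t(Y)\preceq4C.$$

In $L^2$ of the posterior, let $\mathcal V$ be the span of the $m^3$ coordinates of $P$ in private block $k$. Let $D$ be the coordinatewise orthogonal projection of $P$ onto $\mathcal V$, and let $W=P-D$. Then $W$ is supported on the $m^2$ public coordinates, and both $D$ and $W$ have covariance at most $4C$. Thus $X-\bar X=Z+Y+W+D$, with

$$\mathbb E_t\|Z\|_*^2\le2d,\quad\mathbb E_t\|Y\|_*^2\le1,\quad\mathbb E_t\|W\|_*^2\le4m^2,\quad\mathbb E_t\|D\|_*^2\le4m^3.\tag{10}$$

The vector $D$ is a function of $(\tau,V_k)$, and has mean zero given $(\tau,V_{k-1})$.

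For a type $\tau_0$, define

$$q_t(\tau_0)=\mathbb P(\tau=\tau_0\mid\mathcal F_t,V_k),\qquad\omega(\tau_0)=\mathbb P(\tau=\tau_0\mid\mathcal F_{t_k},V_{k-1}).$$

Let $\mathcal B_t$ be the union of the events $\{q_t(\tau)>8\omega(\tau)\}$ and $\{L\ge k,\ V_{k-1}\ne\hat V_{k-1}\}$. Put $\bar D=\mathbb E_t[D\mathbf 1_{\mathcal B_t^c}\mid V_k]$. We claim that

$$\mathbb E_t\|\bar D\|_*^2\le32m.\tag{11}$$

Since $\operatorname{Cov}_t(D)\preceq4C$, the left side is at most four times the squared Hilbert–Schmidt norm of the map $f\mapsto\mathbb E_t[f\mathbf 1_{\mathcal B_t^c}\mid V_k]$ on $\mathcal V$. Enlarging $\mathcal V$ can only increase this norm.

For each value $(\tau_0,V^0)$ of $(\tau,V_{k-1})$ with level at least $k$, take the $m$ coordinates of $v_k$, centered on that event and set to zero elsewhere. The spans of these families are mutually orthogonal, and their sum contains $\mathcal V$. The map vanishes on the spaces with $V^0\ne\hat V_{k-1}$. For a unit vector $f$ in the space of $(\tau_0,\hat V_{k-1})$, conditional Cauchy–Schwarz gives

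$$\mathbb E_t\big(\mathbb E_t[f\mathbf 1_{\mathcal B_t^c}\mid V_k]\big)^2\le8\omega(\tau_0),$$

where $\omega$ is evaluated at $\hat V_{k-1}$. Summing over orthonormal bases and over $\tau_0$ gives at most $8m$, which proves (11).

**Information bounds.** For a function $U$ of $X$, put $\theta^U=\mathbb E_t[\nabla\ell^t\mid U]$, and let $\bar\theta=\mathbb E_t\nabla\ell^t$. Let $I_t(U\mid U')$ be the posterior mutual information between $U$ and the observation in round $t$, given $U'$.

Suppose that $U'$ is a function of $U$. By Pinsker's inequality, the divergence between the laws of that observation given $U$ and given $U'$ is at least $\frac12\|\theta^U-\theta^{U'}\|^2$. In particular, $\mathbb E_t\|\theta^U-\theta^{U'}\|^2\le2I_t(U\mid U')$.

In the sums below, $k$ is the phase containing $t$. The chain rule gives

$$\mathbb E\sum_tI_t(X)\le\log|\mathcal X_m|=O(m^2).\tag{12}$$

Let $\iota_k=\mathrm H(\tau\mid\mathcal F_{t_k},V_{k-1})-\mathrm H(\tau\mid\mathcal F_{t_{k+1}},V_k)$, where $\mathrm H$ is entropy. These differences telescope, so

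$$\mathbb E\sum_tI_t(\tau\mid V_k)\le\sum_k\iota_k\le\log N.\tag{13}$$

Outside $\mathcal W$, the variable $V_{k-1}\mathbf 1\{t_k\le T\}$ is determined by $\tau$ and the records. By Fano's inequality, its entropy given $(\tau,\mathcal F_{t_k})$ is $O(1/m)$. This entropy bounds the expected sum of $I_t(V_{k-1}\mid\tau)$ over phase $k$. Hence

$$\mathbb E\sum_tI_t(\tau,V_{k-1})\le\log N+O(1).\tag{14}$$

Finally, we show that

$$\mathbb E\sum_t\mathbf 1_{\mathcal B_t}\|\theta^{\tau,V_k}-\theta^{V_{k-1}}\|^2=O(m\log m).\tag{15}$$

Fix $k$ and $\tau_0$, and omit $\tau_0$ from $q_t$ and $\omega$. Let $\sigma$ be the first $t\ge t_k$ with $q_t>8\omega$, capped at $t_{k+1}$. The function $\phi(a)=a\log a-a+1$ is convex and nonnegative, and $\phi(a)\ge a$ for $a\ge8$. Since $q_t$ is a martingale,

$$\mathbb P(\tau=\tau_0,\ \sigma<t_{k+1})=\mathbb E[q_\sigma\mathbf 1\{\sigma<t_{k+1}\}]\le\mathbb E[\omega\,\phi(q_\sigma/\omega)]\le\mathbb E[\omega\,\phi(q_{t_{k+1}}/\omega)].$$

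The right side sums to $\iota_k$ over $\tau_0$. So the probability that some $\mathcal B_t$ occurs in phase $k$ is at most $\iota_k+m^{-3}$.

Let $\pi_t$ be the probability of the realized value of $(\tau,V_k)$ given $(\mathcal F_t,V_{k-1})$. In the filtration generated by $(\mathcal F_t,\tau,V_k)$, the process $\log\pi_t$ is nonpositive and has drift at least $\frac12\|\theta^{\tau,V_k}-\theta^{V_{k-1}}\|^2$. The first time $\sigma'$ in phase $k$ at which $\mathcal B_t$ occurs is a stopping time of this filtration. So phase $k$ contributes at most $2\mathbb E[\mathbf 1\{\sigma'<\infty\}\log(1/\pi_{\sigma'})]$ to (15).

Given $V_{k-1}$, the pair $(\tau,V_k)$ has at most $N2^m$ values. Stopping the posterior of each value when it first falls to $a$ or below shows that $\mathbb P(\min_t\pi_t\le a)\le aN2^m$. Integrating this tail bounds the contribution of phase $k$ by

$$2(\iota_k+m^{-3})\log(mN2^m)+2/m.$$

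Summing over $k$ proves (15).

**The regret.** The conditional regret in round $t$ is $-\mathbb E_t\langle\theta^X,X-\bar X\rangle$. By the centering properties above, $\mathbb E_t\langle\theta^X,X-\bar X\rangle$ is the sum of the five terms $\mathbb E_t\langle a,b\rangle$ in the following table. The last two columns come from (10)–(15).

| $a$ | $b$ | $\mathbb E\sum_t\lVert a\rVert^2$ | $\mathbb E_t\lVert b\rVert_*^2$ |
|---|---|---|---|
| $\theta^{\tau,V_{k-1}}-\bar\theta$ | $Z$ | $O(\log m)$ | $O(m^4)$ |
| $\theta^X-\bar\theta$ | $Y+W$ | $O(m^2)$ | $O(m^2)$ |
| $(\theta^{\tau,V_k}-\theta^{V_{k-1}})\mathbf 1_{\mathcal B_t}$ | $D$ | $O(m\log m)$ | $O(m^3)$ |
| $\theta^{\tau,V_k}-\theta^{V_k}$ | $D\mathbf 1_{\mathcal B_t^c}$ | $O(\log m)$ | $O(m^3)$ |
| $\theta^{V_k}-\theta^{V_{k-1}}$ | $\bar D$ | $O(m^2)$ | $O(m)$ |

In each row, the product of the two bounds is $O(m^4\log m)$. By Cauchy–Schwarz, the expected regret is $O(m^2\sqrt{T\log m})=O(\sqrt{dT\log d})$. ∎

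### D.3 Proof of Theorem 4(b)

**The environment.** Fix a key $j^*$. Use $m$ phases of $B=\lfloor T/m\rfloor$ rounds, with zero losses afterwards. At the end of phase $k$, the environment will choose a vector $v_k^*\in\{\pm1\}^m$.

At the start of phase $k$, draw $\zeta^k\in\mathbb R^{m^2}\otimes\mathbb R^m$ with independent $\operatorname{Cos}(1)$ entries. During that phase, let $\mathcal G_t$ consist of the actions and feedback before round $t$, together with $v_1^*,\dots,v_{k-1}^*$. Put $e_t=\zeta^k-\mathbb E[\zeta^k\mid\mathcal G_t]$ and $a=m/\sqrt B$. The loss is

$$\ell^t(y)=\nu_t+c_k(y)-a\langle e_t,y_k^{\rm priv}\rangle,\qquad c_k(y)=\frac1{8m^2}\sum_{l<k}\big(m-\langle v_l^*,y_l^{\rm pub}\rangle\big),$$

where the $\nu_t$ are independent $\operatorname{Cos}(1/2)$ variables.

We have $0\le c_k\le1/4$, and $c_k\ge1/(8m^2)$ on actions of level less than $k$. The last term of the loss is at most $2aM_*\le1/4$ in absolute value when $T\ge\operatorname{poly}(d)$. So $|\ell^t|\le1$.

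At the end of the phase, let $\mathcal G$ be the information accumulated in $\mathcal G_t$, including the last round. Let $\mu_{k,i}$ be a median of $\zeta^k_{j^*,i}$ given $\mathcal G$ and $\zeta^k_{j^*,1},\dots,\zeta^k_{j^*,i-1}$. Set

$$v_{k,i}^*=\operatorname{sign}(\zeta^k_{j^*,i}-\mu_{k,i}).$$

The posterior has a density, so $v_k^*$ is uniform and independent of $\mathcal G$. By induction on $k$, the joint law of the actions, the feedback and $v^*$ does not depend on $j^*$.

**The regret.** Let $z$ be the level-$m$ action with key $j^*$ and signs $v^*$. Then $c_k(z)=0$ for every $k$. The agent's expected reward from $e_t$ is zero. Also, $v_{k,i}^*$ is uncorrelated with both $\mathbb E[\zeta^k_{j^*,i}\mid\mathcal G_t]$ and $\mu_{k,i}$.

Let $Q$ be the expected number of rounds in which the agent plays a level below the current phase. Then

$$\mathbb E[R^T(z)]\ge\frac Q{8m^2}+aB\sum_{k,i}\mathbb E|\zeta^k_{j^*,i}-\mu_{k,i}|.\tag{16}$$

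If $QM_*^2\ge m^2B$, the first term is at least $B/(8M_*^2)$. This exceeds $m^{5/2}\sqrt T$ when $T\ge\operatorname{poly}(d)$, and we are done.

Otherwise, let $n_{k,j,i}$ be the expected sum, over phase $k$, of the squares of entry $(j,i)$ of private block $k$ of $y^t$. It does not depend on $j^*$, and

$$\sum_{k,j,i}n_{k,j,i}\le m^2B+QM_*^2\le2m^2B.$$

So the average of $4a^2n_{k,j,i}$ over the $m^4$ triples is at most $8$. Since $|\zeta^k_{j^*,i}-\mu_{k,i}|\le2$, the scalar form of (4) gives

$$\mathbb E|\zeta^k_{j^*,i}-\mu_{k,i}|\ge\frac12\mathbb E(\zeta^k_{j^*,i}-\mu_{k,i})^2\ge\frac1{2\pi^2(1+4a^2n_{k,j^*,i})}.$$

Average (16) over $j^*$ and apply Jensen's inequality. For some key,

$$\mathbb E\Big[\max_{z\in\mathcal X_m}R^T(z)\Big]\ge\frac{aBm^2}{18\pi^2}=\frac{m^3\sqrt B}{18\pi^2}=\Omega(m^{5/2}\sqrt T)=\Omega(d^{5/8}\sqrt T).\qquad∎$$
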